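\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\D{\mathbb D}\def\M{\mathcal M}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\div{\operatorname{div}}\def\tr{\operatorname{tr}}\def\osc{\operatorname{osc}}
\def\kk{\langle k\rangle}

\begin{document}
\title{THE LINEARIZED CALDER\'ON PROBLEM AND LIPSCHITZ STABILITY FOR MEASURABLE CONDUCTIVITIES IN THE PLANE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the planar linearized Calder\'on problem is injective at every bounded measurable conductivity. It follows that the nonlinear problem is Lipschitz stable, from finitely many measurements, on every compact finite dimensional $C^1$ family in $L^\infty$. For measurable anisotropic conductivities, the kernel of the linearization consists exactly of the bounded Lie derivatives along quasiconformal flows fixing the boundary.
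\end{abstract}

\section{Introduction}

Calder\'on's problem asks for the conductivity of a body, given voltages and currents on its boundary. Let $\Omega\subset\C$ be a bounded domain. A \emph{conductivity} is a measurable function with $1/K\le\gamma\le K$ for some $K\ge1$. For $\varphi\in H^{1/2}(\partial\Omega)=H^1(\Omega)/H^1_0(\Omega)$, let $u_\varphi$ solve
\[
\div(\gamma\nabla u)=0,\qquad u|_{\partial\Omega}=\varphi .
\]
The Dirichlet to Neumann map, and its derivative in a direction $h\in L^\infty$, are given by
\[
\langle\Lambda_\gamma\varphi,\psi\rangle=\int_\Omega\gamma\nabla u_\varphi\cdot\nabla u_\psi,\qquad
\langle\Lambda_\gamma'[h]\varphi,\psi\rangle=\int_\Omega h\nabla u_\varphi\cdot\nabla u_\psi .
\]

Astala and P\"aiv\"arinta \cite{AP} proved that $\gamma\mapsto\Lambda_\gamma$ is injective. Logarithmic stability followed for H\"older conductivities in \cite{BFR}, and for fractional Sobolev conductivities in the work of Clop, Faraco and Ruiz \cite{CFR}. On such classes the logarithm cannot be removed \cite{Ma}. On a finite dimensional family one hopes for a Lipschitz estimate, like that of Alessandrini and Vessella \cite{AV} for piecewise constant conductivities on a known regular partition. Obtaining this for rough conductivities is the first question left open in \cite{CFR}. Faraco and Prats \cite{FP}, who proved stability under any integral modulus of continuity, raise it again and ask for an estimate of the form
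\begin{equation}\label{relative}
\|\gamma_1-\gamma_2\|_{L^2}\le\|\gamma_1-\gamma_2\|_X\;
\eta\left(\frac{\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|}{\|\gamma_1-\gamma_2\|_X}\right),
\qquad \eta(0^+)=0,
\end{equation}
where $X$ is the space carrying the a priori bound.

The difficulty already appears on a segment $\gamma+th$, where a Lipschitz estimate requires $\Lambda'_\gamma[h]\ne0$. Neither uniqueness nor logarithmic stability gives this, as the map $t\mapsto t^3$ shows. One has to solve the linearized problem at a measurable background.

Calder\'on \cite{Ca} solved it at constant $\gamma$; see \cite{DKSU} for local data and \cite{GH} for sharp estimates. Smooth backgrounds can be reached through the Schr\"odinger equation \cite{Bu}, and analytic ones are treated with local data in \cite{BLU}. Piecewise polynomial or piecewise analytic perturbations, which have a sign somewhere on the outer edge of their support, are handled in \cite{LR,Ha}. For general analytic finite dimensional families, uniqueness alone yields H\"older stability \cite{Car} and identifiability from finitely many random measurements \cite{APSS}. As far as we know, the linearized problem was open for general measurable $\gamma$ and $h$. We solve it.

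\begin{Theorem}\label{main}
Let $\Omega$ be a bounded planar domain and $\gamma$ a conductivity in $\Omega$. If $h\in L^\infty(\Omega)$ and $\Lambda_\gamma'[h]=0$, then $h=0$. Equivalently, the products $\nabla u_\varphi\cdot\nabla u_\psi$ span a dense subspace of $L^1(\Omega)$.
\end{Theorem}

For the nonlinear problem, fix any sequence $(\varphi_j)$ with dense span in $H^{1/2}(\partial\Omega)$ and put
\[
\rho_N=\max_{i,j\le N}|\langle(\Lambda_{\gamma_1}-\Lambda_{\gamma_2})\varphi_i,\varphi_j\rangle| .
\]

\begin{Theorem}\label{stab}
Let $\mathcal F$ be a set of conductivities with a common $K$, relatively compact in $L^2(\Omega)$. Let $X$ be a normed space of functions whose unit ball is bounded in $L^\infty(\Omega)$ and relatively compact in $L^2(\Omega)$. For every $\varepsilon>0$ there are $N$ and $C$ such that
\[
\|\gamma_1-\gamma_2\|_{L^2}\le C\rho_N+\varepsilon\|\gamma_1-\gamma_2\|_X
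\]
whenever $\gamma_1,\gamma_2\in\mathcal F$ and $\gamma_1-\gamma_2\in X$. In particular \eqref{relative} holds for some modulus of continuity $\eta$.
\end{Theorem}

This covers the classes of \cite{CFR}, with $X=W^{\alpha,p}\cap L^\infty$, and those of \cite{FP}, with $X=B^\omega_p\cap L^\infty$.

\begin{Cor}\label{lip}
Let $\mathcal F$ be a compact set of conductivities in a finite dimensional $C^1$ submanifold of $L^\infty(\Omega)$. There are $N$ and $C$ such that
\[
\|\gamma_1-\gamma_2\|_{L^\infty}\le C\rho_N,\qquad\gamma_1,\gamma_2\in\mathcal F .
\]
\end{Cor}

For instance, $\mathcal F$ may consist of all $\gamma$ with $1/K\le\gamma\le K$ in an arbitrary finite dimensional affine subspace, such as the functions that are constant on the sets of a finite measurable partition. The counterexample announced in \cite{OA} rules out the analogous statement in three dimensions.

Theorem \ref{main} comes from a description of the kernel in the anisotropic case. Let $\sigma$ be a measurable symmetric matrix field with $I/K\le\sigma\le KI$. For a quasiconformal map $\Phi$ write
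\[
\Phi^*\sigma=\det D\Phi\,(D\Phi)^{-1}(\sigma\circ\Phi)(D\Phi)^{-T}.
\]
By \cite{ALP}, $\Lambda_\sigma$ determines $\sigma$ up to such pullbacks. A \emph{quasiconformal flow} is a jointly continuous one-parameter group of quasiconformal maps $\Phi_t:\C\to\C$ whose distortion is locally bounded in $t$.

\begin{Theorem}\label{aniso}
Let $\sigma$ be as above in the unit disc $\D$, and let $h$ be a bounded measurable symmetric matrix field. Then $\Lambda'_\sigma[h]=0$ if and only if there is a quasiconformal flow, equal to the identity off $\D$, such that for every $t$
\begin{equation}\label{lie}
\Phi_t^*\sigma=\sigma+\int_0^t\Phi_s^*h\,ds\qquad\text{a.e. in }\D .
\end{equation}
\end{Theorem}

Thus every perturbation that is invisible to first order integrates to an exactly invisible deformation. For the background $\sigma=I$ see \cite[Section 6]{CF}.

Section \ref{scheme} collects known tools and explains the strategy. Section \ref{red} contains a reduction and the singular solutions we need. The main estimates are in Section \ref{growth}. They are applied in Section \ref{order}, and the theorems are proved in Section \ref{end}.

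Some questions remain. The constants in Theorem \ref{stab} and Corollary \ref{lip} come from compactness, so $\eta$ is not explicit. We do not know whether the $L^\infty$ norm can be dropped from the norm of $X$. Partial boundary data are not treated.

\subsection*{Notation}
We identify $\C$ with the space of real column vectors, and $J$ is the matrix of multiplication by $i$. For a disc $D$, $\lambda D$ is its concentric dilate, and $\Delta=2\D$. We write $\kk=1+|k|$, and $\partial_1,\partial_2$ are the derivatives in $\Re k$ and $\Im k$. Constants may depend on $K$ and $\|h\|_\infty$.

\section{Scheme of the proof}\label{scheme}

Here $\gamma$ is a scalar conductivity on $\C$, equal to $1$ off $\D$.

\paragraph{The first order system.}
For $f=u+iv\in W^{1,2}_{loc}$ put $Lf=\nabla v-\gamma J\nabla u$. We call $f$ a \emph{solution} if $Lf=0$. This is the Beltrami equation $\overline\partial f=\mu\overline{\partial f}$ with $\mu=\frac{1-\gamma}{1+\gamma}$. Solutions form a real vector space, and in a disc their real parts are exactly the $\gamma$-harmonic functions. If a matrix $Q$ has rows $q_1,q_2$, expanding the square gives
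\begin{equation}\label{alg}
|Q|^2\le2K\det Q+K^2|q_2-\gamma Jq_1|^2 .
\end{equation}
Solutions are $K$-quasiregular, with pointwise distortion at most $\max(\gamma,1/\gamma)$.

\paragraph{Quasiconformal tools.}
A \emph{principal map} is a $K$-quasiconformal map of $\C$, conformal off $\overline\D$, with $\phi(z)=z+a/z+O(z^{-2})$. We use the following standard facts \cite{AIM}.

\begin{itemize}
\item[(Q1)] A $K$-quasiregular map defined off a finite set and holomorphic off $\overline\D$ equals $H\circ\phi$, with $\phi$ principal and $H$ holomorphic (Sto\"\i low factorization). The local version gives unique continuation for $\gamma$-harmonic functions.

\item[(Q2)] $K$-quasiconformal maps of $\C$ are quasisymmetric, with control function $C\max(t^K,t^{1/K})$. Principal maps form a compact family and satisfy $|a|\le1$, $|\phi(z)-z|\le3$ and, on bounded sets,
\[C^{-1}|z-w|^K\le|\phi(z)-\phi(w)|\le C|z-w|^{1/K}.\]

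\item[(Q3)] Let $D$ have radius $r$, and let $\omega\in W^{1,2}(2D;\R^2)$ satisfy $|D\omega|^2\le M\det D\omega+|S|^2$. For $p>2$ close enough to $2$,
\[
\osc_D\omega+r^{1-2/p}\|D\omega\|_{L^p(D)}\le C\big(\|D\omega\|_{L^2(2D)}+r^{1-2/p}\|S\|_{L^p(2D)}\big),
\]
and $\|D\omega\|_{L^2(2D)}$ may be replaced by $\osc_{2D}\omega$ (Caccioppoli and Gehring). The same bounds hold for $\gamma$-harmonic functions, with $S=0$. Hence, if uniformly elliptic $\gamma_j$ converge in $L^1_{loc}$, then locally bounded solutions have a subsequence converging, locally uniformly and in $W^{1,2}_{loc}$, to a solution of the limit equation.

\item[(Q4)] If a solution $F$ has no zeros in $3D$, then $\osc_{2D}\log|F|\le C\osc_{3D}\arg F$. This follows by factorizing $\log F$ and using the Borel--Carath\'eodory inequality.
\end{itemize}

\paragraph{Complex geometric optics solutions.}
By (Q1) and Liouville's theorem, an entire solution $f=e^{kz}(\xi z^n+O(z^{n-1}))$, $n\ge0$, has the form
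\begin{equation}\label{fact}
f=e^{k\phi}\,p(\phi),\qquad\phi\text{ principal},\quad p(w)=\xi w^n+\dots\text{ a polynomial}.
\end{equation}

\begin{Theorem}[\cite{AP}]\label{cgo}
For $k,\xi\in\C$ there is a unique entire solution $F_\xi(z,k)=e^{kz}(\xi+O(1/z))$. It equals $\xi e^{k\phi}$ for a principal $\phi$ depending on $\xi,k$. It is real linear in $\xi$ and smooth in $k$.
\end{Theorem}

Indeed, let $\mathcal C$ and $T$ be the Cauchy and Beurling transforms. Then $F_\xi=e^{kz}(\xi+\mathcal C\varphi)$, where $\varphi\in L^p(\D)$ solves
\[
\varphi-\mu e^{\overline{kz}-kz}\,\overline{(T+k\mathcal C)\varphi}=\mu e^{\overline{kz}-kz}\,\overline{k\xi}.
\]
For $p>2$ near $2$ the operator on the left has index zero, is injective by \eqref{fact}, and is smooth in $k$. In particular the expansion at infinity may be differentiated in $k$.

\paragraph{Frames.}
A \emph{frame} on a disc is a $2\times2$ matrix $\Psi$ whose columns are solutions and whose determinant is positive. This is a generating pair in the sense of Bers \cite{Be}. For independent $\xi,\xi'$ the quotient $\Psi\xi/\Psi\xi'$ is never real. Hence
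\begin{equation}\label{args}
\osc(\arg\Psi\xi-\arg\Psi\xi')\le\pi\qquad(\xi,\xi'\ne0).
\end{equation}
The formula $\Psi(z,k)\xi=F_\xi(z,k)$ defines a frame on $\C$, with $\Psi(z,0)=I$.

\paragraph{Strategy.}
If $\Lambda'_\gamma[h]=0$, the first variation $Pf$ of every solution $f$ can be taken to vanish off $\D$. We show that $P$ is a vector field.

The asymptotics of \cite{AP} determine $\Psi$ only up to factors $e^{o(|k|)}$, which is too coarse to control $B=(P\Psi)\Psi^{-1}$. We prove instead that $\tr B=O(|k|^2)$, however ill conditioned $\Psi$ may be. This estimate was suggested by the dimer model, where logarithmic derivatives of determinants are sums of edge probabilities \cite{Ke}.

Next we show that the values of $k$ where $\Psi$ is very ill conditioned cannot form long paths. The maximum principle for the $\overline\partial_k$ equation of \cite{AP} then bounds all of $B$ by a power of $|k|$. Counting zeros in $k$ shows that $P$ has finite order. The trace estimate excludes orders above two, and the symmetry of Green's function excludes order two. Finally we integrate the vector field, in the spirit of Reimann \cite{Re}, with Green's function in place of the logarithm of the distance.

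\section{Reduction to scalar backgrounds and singular solutions}\label{red}

\subsection{The operator $P$}
By the measurable Riemann mapping theorem, $\sigma=\psi^*(\gamma I)$ for a scalar conductivity $\gamma$ and a quasiconformal map $\psi$ of $\C$ with $\psi(\D)=\D$; compare \cite{ALP}. Both conditions in Theorem \ref{aniso} are invariant under pullback by $\psi$. Until the end of Section \ref{flow} we therefore assume:
\begin{quote}
$\gamma$ is scalar and equal to $1$ off $\D$, $h$ is a bounded symmetric matrix field vanishing off $\D$, and $\Lambda'_\gamma[h]=0$ in $\D$.
\end{quote}

\begin{Lemma}\label{P}
There is a real linear map $P$ from entire solutions to continuous $W^{1,2}$ functions vanishing off $\D$ such that
\[
L(Pf)=Jh\nabla\Re f,\qquad\sup|Pf|\le C\osc_\Delta\Re f .
\]
\end{Lemma}
\begin{proof}
Let $u=\Re f$, and choose $\dot u\in H^1_0(\D)$ so that $V=\gamma\nabla\dot u+h\nabla u$ is divergence free in $\D$. If $w\in H^1(\D)$ is $\gamma$-harmonic, both terms of $\int_\D V\cdot\nabla w$ vanish. So $V$ is orthogonal to all of $\nabla H^1(\D)$, and its extension by zero is divergence free in $\C$. Thus $JV=\nabla\dot v$ with $\dot v=0$ off $\D$. Put $Pf=\dot u+i\dot v$. Continuity and the bound follow from \eqref{alg} and (Q3).
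\end{proof}

\subsection{Green's function}

\begin{Lemma}\label{green}
There is a symmetric function $G(x,y)=G_x(y)$, continuous off the diagonal, with $G_x\in W^{1,q}_{loc}$ for $q<2$ and $-\div(\gamma\nabla G_x)=\delta_x$. Moreover, $G_x$ and $G_x-G_{x'}$ are the real parts of multivalued solutions
\begin{equation}\label{rep}
-\frac1{2\pi}\log(\phi_x-\phi_x(x))\qquad\text{and}\qquad-\frac1{2\pi}\log\frac{\phi-\phi(x)}{\phi-\phi(x')},
\end{equation}
where $\phi_x$ and $\phi=\phi_{x,x'}$ are principal.
\end{Lemma}
\begin{proof}
For smooth $\gamma$ take the fundamental solution with $G_x(y)=-\frac1{2\pi}\log|y|+o(1)$ at infinity. It is symmetric by Green's identity. Let $w$ be $G_x$ or $G_x-G_{x'}$. Its conjugate $w^*$ has periods $\pm1$, so $e^{-2\pi(w+iw^*)}$ is single valued and $K$-quasiregular, with one simple zero and one simple pole on the sphere. Now (Q1) gives \eqref{rep}.

Let $A=\{\rho<|\cdot-x|<2\rho\}$. From \eqref{rep}, (Q2) and (Q3),
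\begin{equation}\label{dyadic}
\begin{aligned}
\|\nabla G_x\|_{L^2(A)}&\le C,\\
\|\nabla G_y\|_{L^2(A)}&\le C(\rho/|x-y|)^{1/K}&&\text{if }8\rho\le|x-y|,\\
\|\nabla(G_x-G_y)\|_{L^2(A)}&\le C(|x-y|/\rho)^{1/K}&&\text{if }\rho\ge8|x-y|.
\end{aligned}
\end{equation}
The first line gives uniform $W^{1,q}_{loc}$ bounds. For general $\gamma$, take smooth approximations equal to $1$ off $\D$. Their Green functions are locally bounded and equicontinuous off the diagonal. All assertions, including \eqref{dyadic}, pass to a subsequential limit.
\end{proof}

Define $\dot G(x,y)=-\int h\nabla G_x\cdot\nabla G_y$. As a function of $y\ne x$, this potential solves $\div(\gamma\nabla\dot G+h\nabla G_x)=0$. Summing \eqref{dyadic} over dyadic annuli gives
\[
\int_{D(y,\rho)}|\nabla G_x||\nabla G_y|\le C\Big(1+\log^+\frac{\rho}{|x-y|}\Big).
\]
Using the last line of \eqref{dyadic} far from the poles, we obtain
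\begin{equation}\label{Gdot}
|\dot G(x,y)|\le C\Big(1+\log^+\frac1{|x-y|}\Big),\quad
|\dot G(x,y)-\dot G(x',y)|\le C\Big(1+\Big|\log\frac{|x-y|}{|x'-y|}\Big|\Big).
\end{equation}

Let $u$ be $\gamma$-harmonic in a disc $D$, and let $w$ be $\gamma$-harmonic off a compact subset of $D$. Take $\chi\in C_c^\infty(D)$ equal to $1$ near that subset and put
\[
[w,u]=\int\gamma\,(u\nabla w-w\nabla u)\cdot\nabla\chi .
\]
This is independent of $\chi$ and invariant under dilations, and $[G_x,u]=u(x)$. If the conductivity is a constant $\gamma_0$ on the annulus of integration, then
\begin{equation}\label{flat}
[\Re(az^{-l}),\Re(bz^m)]=2\pi\gamma_0\,l\,\Re(ab)\,\delta_{lm},\qquad l\ge1,\ m\in\mathbb Z .
\end{equation}

The functions $p_{l,\xi}=\Re\partial_1^lF_\xi(\cdot,0)$ are $\gamma$-harmonic and equal $\Re(\xi z^l+O(z^{l-1}))$. If $w=\Re\sum_{l\ge1}c_lz^{-l}$ near infinity, \eqref{flat} gives the triangular system
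\begin{equation}\label{triang}
[w,p_{l,\xi}]=2\pi l\Re(c_l\xi)+(\text{a fixed linear function of }c_1,\dots,c_{l-1}).
\end{equation}

\begin{Lemma}\label{runge}
The functions $\Re F_\xi(\cdot,k)$ span a dense subspace of the $\gamma$-harmonic functions in any disc $D$, for locally uniform convergence.
\end{Lemma}
\begin{proof}
Let a measure $\nu$ with compact support in $D$ annihilate them. Then it annihilates the constants and all $p_{l,\xi}$. The potential $w=\int G_x\,d\nu(x)$ tends to zero at infinity and satisfies $[w,u]=\int u\,d\nu$. By \eqref{triang} it vanishes near infinity, hence off a closed subdisc of $D$ by unique continuation. So $\int u\,d\nu=0$ for every $u$ that is $\gamma$-harmonic in $D$.
\end{proof}

\subsection{Multipoles}
Let $\M_n(x)$ be the set of solutions in $\C\setminus\{x\}$ of the form
\[
g=p\Big(\frac1{\phi-\phi(x)}\Big),
\]
with $\phi$ principal and $p$ a polynomial of degree at most $n$ with $p(0)=0$. The \emph{order} of $g$ is $\deg p$, which is the topological degree of $g$ on the sphere. Let $c(g)\in\C^n$ consist of the first $n$ Laurent coefficients of $g$ at infinity.

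\begin{Lemma}\label{multi}
$\M_n(x)$ is a real vector space and $c:\M_n(x)\to\C^n$ is an isomorphism. Its inverse $g_{x,c}(y)$ is continuous in $(x,c,y)$ for $y\ne x$.
\end{Lemma}
\begin{proof}
Since $1/(\phi(y)-\phi(x))=1/y+O(y^{-2})$, the coefficients of $p$ are obtained from $c(g)$ through a unipotent triangular system, whose entries are bounded when $x$ is. So $c(g)=0$ forces $g=0$. Also, by (Q2), any sequence of multipoles with $x$ and $c(g)$ bounded has a subsequence converging to a multipole of no greater order.

Let $g,g'\in\M_n(x)$ be nonzero. The set of real $t$ with $g+tg'\in\M_n(x)$ is closed by this compactness. To prove it open, it suffices to show that it contains a neighbourhood of $0$. On small circles about $x$, each of $|g|$ and $|g'|$ has comparable maximum and minimum, by (Q2). So either $|g'|\le C|g|$ on a sequence of shrinking circles, or $g=o(g')$ at $x$. In both cases, for small $t\ne0$, the function $g+tg'$ has winding number at least $-n$ on arbitrarily small circles. It grows at most like a power at $x$, so (Q1) puts it in $\M_n(x)$. Hence $\M_n(x)$ is a vector space and $c$ is injective.

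If $\gamma=1$ near $x$, a Neumann series gives solutions $\xi(y-x)^{-l}+\mathcal C\varphi$ for $1\le l\le n$, so $c$ is onto. In general, replace $\gamma$ by $1$ on shrinking discs about $x$ and use compactness. Continuity follows from compactness and uniqueness.
\end{proof}

\section{Uniform polynomial growth}\label{growth}

\subsection{A trace estimate}
We let $P$ act on matrices column by column.

\begin{Prop}\label{trace}
Let $\Psi$ be a frame on $\overline\Delta$ whose columns are entire solutions. Suppose that $\osc_\Delta(\arg\Psi\xi_0-\Im(k\phi))\le\pi$ for some $\xi_0\ne0$, some $k\in\C$ and some principal $\phi$. Then
\[
|\tr(\Psi^{-1}P\Psi)|\le C\kk^2\qquad\text{in }\Delta .
\]
\end{Prop}
\begin{proof}
\emph{A boundary value problem.} For $\omega\in W^{1,2}(\Delta;\R^2)$, the product rule gives $L(\Psi\omega)=q_2-\gamma Jq_1$, where $q_1,q_2$ are the rows of $\Psi D\omega$. The terms with derivatives of $\Psi$ cancel because its columns are solutions. Writing $S=q_2-\gamma Jq_1$, we get from \eqref{alg}
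\begin{equation}\label{point}
\frac{|\Psi D\omega|^2}{\det\Psi}\le2K\det D\omega+K^2\frac{|S|^2}{\det\Psi}.
\end{equation}
Let $\mathcal H$ be the space of $\omega$ with $\omega_2\in H^1_0(\Delta)$ and $\int_\Delta\omega_1=0$. For $\omega\in\mathcal H$ we have $\int_\Delta\det D\omega=0$, so
\begin{equation}\label{energy}
\int_\Delta\frac{|\Psi D\omega|^2}{\det\Psi}\le K^2\int_\Delta\frac{|S|^2}{\det\Psi}.
\end{equation}
This inequality holds for any continuous $\Psi$ with positive determinant. Deform $(\gamma,\Psi)$ to $(1,I)$, where $\omega\mapsto\nabla\omega_2-J\nabla\omega_1$ is onto by the Helmholtz decomposition. The method of continuity shows that $\omega\mapsto S$ is an isomorphism $\mathcal H\to L^2(\Delta;\R^2)$.

\emph{Cells.} Let $\delta=c/\kk$ with $c$ small, and let $\{\phi(y_j)\}$ be a maximal $\delta$-separated subset of $\phi(\overline\D)$. It has at most $C\kk^2$ points. Let $D_j$ be the smallest disc centred at $y_j$ that contains $\phi^{-1}(D(\phi(y_j),\delta))$, and let $r_j$ be its radius. These discs cover $\overline\D$. By (Q2), $3D_j\subset\Delta$ and $\osc_{3D_j}k\phi\le C$. Then \eqref{args} and (Q4) give
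\begin{equation}\label{harn}
C^{-1}|\Psi(y_j)\xi|\le|\Psi\xi|\le C|\Psi(y_j)\xi|\quad\text{in }2D_j,\text{ for all }\xi .
\end{equation}

Split $h=\sum h_j$ with $|h_j|\le|h|\chi_{D_j}$. Define a matrix field $A_j$ by letting $\omega=A_j\xi\in\mathcal H$ solve $L(\Psi\omega)=S$ with $S=Jh_j\nabla\Re(\Psi\xi)$. By uniqueness, $\Psi^{-1}P\Psi-\sum A_j$ is constant.

\emph{The contribution of one cell.} By (Q3) and \eqref{harn}, $r_j^{1-2/p}\|S\|_p\le C|\Psi(y_j)\xi|$. Put $\hat\omega=\Psi(y_j)\omega$. In $2D_j$ the matrix $\Psi\Psi(y_j)^{-1}$ and its inverse are bounded. Hence \eqref{point} gives $|D\hat\omega|^2\le M\det D\hat\omega+C|S|^2$ there, with $M=M(K)$, and \eqref{energy} gives $\|D\hat\omega\|_{L^2(2D_j)}\le C\|S\|_2$. By (Q3),
\begin{equation}\label{cell}
\osc_{D_j}\Psi(y_j)\omega\le C|\Psi(y_j)\xi| .
\end{equation}

The map $\omega$ is continuous in $\Delta$, and we claim that $\omega(\Delta)=\omega(\overline{D_j})$. Let $0\le\chi\in C_c^\infty(\R^2)$ vanish on $\omega(\overline{D_j})$, and let $Y$ be its primitive in the first variable, starting from $-\infty$. Since $\omega_2\in H^1_0(\Delta)$,
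\[
\int_\Delta\chi(\omega)\det D\omega=\int_\Delta\det D\big(Y(\omega),\omega_2\big)=0 .
\]
Off $D_j$ we have $S=0$. So by \eqref{point} the first integrand is nonnegative, and $D\omega=0$ a.e.\ where $\chi(\omega)>0$. Thus $\operatorname{dist}(\omega,\omega(\overline{D_j}))$ has zero gradient, which proves the claim.

Consequently \eqref{cell} holds with $\Delta$ in place of $D_j$. As $\xi$ is arbitrary,
\[
|\Psi(y_j)(A_j(z)-A_j(z'))\Psi(y_j)^{-1}|\le C,\qquad z,z'\in\Delta .
\]
The trace is invariant under conjugation, so $\osc_\Delta\tr A_j\le C$. Sum over $j$ and recall that $P\Psi=0$ off $\D$.
\end{proof}

\subsection{Estimates in the $k$ variable}
From now on $\Psi=\Psi(z,k)$ is the frame of Theorem \ref{cgo}. Put
\[
B=(P\Psi)\Psi^{-1},\qquad W_j=\Psi^{-1}\partial_j\Psi,\qquad\kappa=s_1/s_2,
\]
where $s_1\ge s_2$ are the singular values of $\Psi$.

\begin{Lemma}\label{kder}
For $z\in\Delta$ we have $|W_j|\le C\kk$, $\ |\tr B|\le C\kk^2$ and $|\partial_jB|\le C\kk^3\kappa$.
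\end{Lemma}
\begin{proof}
Let $|\xi|=1$ and $\xi'=i^{j-1}\xi$. From $F_\xi=\xi e^{k\phi}$ and (Q2),
\begin{equation}\label{expan}
\partial_jF_\xi=\xi'e^{kz}(z+ka+O(1/z)),\qquad|a|\le1 .
\end{equation}
Fix $z_0\in\overline\Delta$ and let $b=W_j(z_0)\xi$. The solution $\partial_jF_\xi-F_b$ vanishes at $z_0$. By \eqref{fact} it equals, for another principal $\phi$,
\[
\xi'e^{k\phi}(\phi-\phi(z_0))=\xi'e^{kz}(z+ka'-\phi(z_0)+O(1/z)),\qquad |a'|\le 1 .
\]
Comparing constant terms gives $|b|\le2|k|+5$.

The second bound is Proposition \ref{trace}. For the third, let $N$ be a constant matrix with $|N|\le c/\kk$, so that $|W_jN|\le1/2$ on $\overline\Delta$. Then
\[\Psi_N=\Psi+\partial_j\Psi\,N=\Psi(I+W_jN)\]
is a frame on $\overline\Delta$ whose first column is nowhere a real multiple of $F_i$. So Proposition \ref{trace} applies to it. Let $V=\Psi^{-1}(\partial_jB)\Psi$. Since $P\Psi_N=B\Psi_N+\Psi VN$,
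\[
\tr(\Psi_N^{-1}P\Psi_N)=\tr B+\tr(VN'),\qquad N'=N(I+W_jN)^{-1}.
\]
At a fixed $z$, every $N'$ with $|N'|\le c/(2\kk)$ occurs: take $N=(I-N'W_j)^{-1}N'$. Hence $|V|\le C\kk^3$, and $|\partial_jB|\le\kappa|V|$.
\end{proof}

Fix $z$ and a number $\gamma_0>0$, and write $\tilde w=\Re w+i\Im w/\gamma_0$. Let $\ell$ be a real linear functional on entire solutions, continuous for locally uniform convergence. Its \emph{symbol} $\hat\ell:\C\to\C$ is defined by
\[
\ell(F_\xi(\cdot,k))=\Re\big(\hat\ell(k)\tilde F_\xi(z,k)\big)\qquad\text{for all }\xi .
\]
The next lemma is a form of the $\overline\partial_k$ equation of \cite{AP}.

\begin{Lemma}\label{symbol}
Every symbol is smooth and locally quasiregular. Hence it is constant, or else it is open and its zeros are isolated and of positive index.
\end{Lemma}
\begin{proof}
By \eqref{expan}, $\partial_2F_\xi-\partial_1F_{i\xi}=e^{kz}(b+O(1/z))$ for some $b$, so it equals $F_b$. That is, $\partial_2\Psi-\partial_1\Psi J=\Psi Z(k)$ with $Z$ independent of $z$. The matrix $\tilde\Psi=\tilde\Psi(z,k)$ and the row $\ell(\Psi)$ satisfy the same equation. Writing $\ell(\Psi)=\beta\tilde\Psi$, we get $(\partial_2\beta)\tilde\Psi=(\partial_1\beta)\tilde\Psi J$. So $\hat\ell=\beta_1-i\beta_2$ has Jacobian $|(\partial_1\beta)\tilde\Psi|^2/\det\tilde\Psi$, which is locally comparable to $|D\hat\ell|^2$.
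\end{proof}

\begin{Theorem}\label{poly}
For $z\in\D$ and $k\in\C$ we have $|B(z,k)|\le C\kk^{22K^2}$.
\end{Theorem}
\begin{proof}
Fix $z$, let $\epsilon=1/(2K^2)$, and let $R$ be a large integer. Tile $[-R,R]^2$ by closed squares of side $1/R$. Call a square \emph{bad} if $\kappa(z,\cdot)\ge R^5$ on all of it, and \emph{good} otherwise. By the bound for $W_j$, $\log\kappa$ is $CR$-Lipschitz. So $\kappa\le CR^5$ on good squares.

We claim that no chain of touching bad squares joins $\{|k|\le2R^\epsilon\}$ to $\{|k|\ge R/2\}$. Otherwise there is a unit speed polygonal path $k(t)$, of length at most $CR^3$, from $|k|=2R^\epsilon$ to $|k|=R/2$, on which $\kappa\ge R^5$.

Choose a continuous unit vector $\xi(t)$ with $|\Psi(z,k(t))\xi|=s_1$. It is a simple eigenvector of $\Psi^T\Psi$, so $|\xi'|\le|(\Psi^T\Psi)'|/(s_1^2-s_2^2)\le CR$. Put $F^+=\Psi\xi$ and $F^-=\Psi J\xi$, so that $|F^+(z)|=s_1$ and $|F^-(z)|=s_2$. Write $F^+=\xi e^{k\phi}$ and let
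\[
\theta(t)=\log F^+(z+r)-\log F^+(z)=k\,(\phi(z+r)-\phi(z)),
\]
where $r\in(0,1/3)$ is fixed so that $|\theta(0)|=1$. By (Q2), $r\ge cR^{-K\epsilon}$. At the end of the path we therefore have $|\theta|\ge cRr^K\ge cR^{1/2}$.

On the other hand, Lemma \ref{kder} gives $\partial_tF^+=\omega_1F^++\omega_2F^-$ with real functions $|\omega_i|\le C_1R$ on $\Delta$. Let $\alpha=\omega_1(z)$ and consider the solution
\[
H=\partial_tF^+-\alpha F^++2C_1RF^-=(\omega_1-\alpha)F^++(\omega_2+2C_1R)F^- .
\]
Then $(F^+,H)$ is a frame on $\Delta$, and $|H(z)|\le3C_1Rs_2$. As long as $|\theta|\le2$, quasisymmetry bounds the oscillation of $\arg F^+$ on $D(z,3r)$. By \eqref{args} and (Q4), on $D(z,2r)$ we then have $|H|+R|F^-|\le CRs_2$ and $|F^+|\ge s_1/C$. Hence
\[
|\partial_t\log F^+-\alpha|\le CR/\kappa\le CR^{-4}
\]
at both $z$ and $z+r$, and so $|\theta'|\le CR^{-4}$. The path has length at most $CR^3$, so $|\theta|$ never reaches $2$. This contradiction proves the claim.

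Take the squares meeting $\{|k|\le R^\epsilon\}$, together with all bad squares joined to them by chains of bad squares. Their union is connected and lies in the interior of $[-R,R]^2$. Its outer boundary $\Gamma$ is a connected union of edges of good squares, of total length at most $CR^3$. By Lemma \ref{kder}, $\osc_\Gamma B(z,\cdot)\le CR^{3+3+5}$.

Up to complex conjugation, the rows of $B(z,\cdot)$ are the symbols of $\Re Pf(z)$ and $\Im Pf(z)$ with $\gamma_0=1$. By Lemma \ref{symbol} and the maximum principle, their oscillation inside $\Gamma$ is also at most $CR^{11}$. Since $B(z,0)=0$, we get $|B(z,k)|\le CR^{11}$ for $|k|\le R^\epsilon$.
\end{proof}

\section{The order of $P$}\label{order}

\subsection{Blow-up at Lebesgue points}
Let $z\in\D$ be a Lebesgue point of $\gamma$, and take $\gamma_0=\gamma(z)$ in the definitions of $\tilde w$ and $\hat\ell$. With a logarithm that is continuous in the space variable, put
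\[
\theta_r(k)=\log\tilde F_1(z+r,k)-\log\tilde F_1(z,k).
\]
Below, $o(1)$ refers to $r\to0$ and is locally uniform in $\zeta$.

\begin{Lemma}\label{blow}
\begin{itemize}
\item[(a)] If $g$ is a multipole at $z$ of order $m\ge1$, then $|\tilde g(z+r)|=r^{-m+o(1)}$ and $\tilde g(z+r\zeta)/\tilde g(z+r)=\zeta^{-m}+o(1)$ for $\zeta\neq0$.
\item[(b)] Each $\theta_r:\C\to\C$ is proper and of degree one. For fixed $k$, $\theta_r(k)\to0$.
\item[(c)] For each $M$, uniformly over $\xi\ne0$ and $k$ with $|\theta_r(k)|\le M$,
\[
|k|\le r^{-1-o(1)},\qquad\tilde F_\xi(z+r\zeta,k)/\tilde F_\xi(z,k)=e^{\theta_r(k)\zeta}+o(1).
\]
\end{itemize}
\end{Lemma}
\begin{proof}
If $f$ is a solution for $\gamma$, then $\tilde f$ is a solution for $\gamma/\gamma_0$. Let $\mathcal Q$ be the family of quasiconformal maps of $\C$ with pointwise distortion at most $\max(\gamma/\gamma_0,\gamma_0/\gamma)$. After rescaling at $z$, their Beltrami coefficients tend to zero in $L^1_{loc}$. By compactness, uniformly in $\psi\in\mathcal Q$,
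\begin{equation}\label{conf}
\frac{\psi(z+r\zeta)-\psi(z)}{\psi(z+r)-\psi(z)}=\zeta+o(1),\qquad
\frac{|\psi(z+r)-\psi(z)|}{|\psi(z+1)-\psi(z)|}=r^{1+o(1)} .
\end{equation}
The second relation follows by iterating the first with $\zeta=2$. By Sto\"\i low factorization, $\tilde g$ is a polynomial of degree $m$ in $1/(\psi-\psi(z))$ with $\psi\in\mathcal Q$. This gives (a).

The map $w\mapsto\tilde w$ lifts under the exponential to a diffeomorphism of $\C$ at bounded distance from the identity. Hence $\log\tilde F_\xi\in\mathcal Q$ for $k,\xi\ne0$, and
\[\theta_r(k)=k(\phi(z+r)-\phi(z))+O(1),\qquad\text{where }F_1=e^{k\phi}.\]
By (Q2), moving $r$ to $7$ is a proper homotopy, and $\Re(\phi(z+7)-\phi(z))\ge1$. So the degree is one. By \eqref{conf}, $|\theta_r(k)|=r^{1+o(1)}|\theta_1(k)|$, while $|\theta_1(k)|\ge c|k|-C$. This gives the rest of (b) and the bound for $k$ in (c).

Let $\theta^\xi$ be defined like $\theta=\theta_r(k)$, with $F_\xi$ in place of $F_1$. By \eqref{args} and \eqref{conf}, for each fixed $\lambda$ and all $|\zeta|\le\lambda$,
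\[
|\Im((\theta^\xi-\theta)\zeta)|\le\pi+o(1)(|\theta^\xi|+M).
\]
Since $\lambda$ is arbitrary, $\theta^\xi-\theta\to0$ uniformly. Now \eqref{conf} gives (c).
\end{proof}

\subsection{Finite order}
Fix an integer $n>22K^2$, and extend $[\cdot,u]$ complex linearly.

\begin{Prop}\label{finite}
There are $g_x^1,g_x^2\in\M_n(x)$, continuous in $x$ and zero for $x\notin\D$, such that the kernel $E(x,y)=\Re g_x^1(y)+i\Re g_x^2(y)$ satisfies
\begin{equation}\label{kernel}
Pf(x)=[E(x,\cdot),\Re f]
\end{equation}
for all $x\in\C$ and all entire solutions $f$.
\end{Prop}
\begin{proof}
Let $z\in\D$ be a Lebesgue point, and let $\ell(f)$ be $\Re Pf(z)$ or $\Im Pf(z)$. For $g\in\M_n(z)$ put $\lambda_g(f)=[\Re g,\Re f]$. All these functionals kill constants, so their symbols vanish at $k=0$.

Let $g$ have order $m\ge1$. Compute the bracket at scale $r$, using Lemma \ref{blow}, (Q3) and \eqref{flat}. This gives
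\[
\hat\lambda_g(k)=\frac{2\pi\gamma_0}{(m-1)!}\,\tilde g(z+r)\big(\theta_r(k)^m+o(1)\big),
\]
uniformly on the closure of the bounded open set $O_r=\{|\theta_r|<1\}$. For small $r$, the degree of $\hat\lambda_g$ on $O_r$ with respect to $0$ is therefore $m$. Every finite set lies in $O_r$ for small $r$. By Lemma \ref{symbol}, $\hat\lambda_g$ has at most $m$ zeros in $\C$.

By Theorem \ref{poly}, $|\hat\ell|\le r^{-22K^2-o(1)}$ on $\overline{O_r}$. If $m=n$ this is $o(|\tilde g(z+r)|)$. So in that case $\hat\lambda_g-\hat\ell$ also has at most $n$ zeros.

The first count shows that $g\mapsto(\hat\lambda_g(1),\dots,\hat\lambda_g(n))$ is injective on $\M_n(z)$, hence onto $\C^n$. Choose $g$ so that $\hat\lambda_g-\hat\ell$ vanishes at $0,1,\dots,n$. If this symbol were not identically zero, its $n+1$ zeros would persist under a small perturbation of $g$ to a multipole of order exactly $n$. That contradicts the second count. So $\hat\ell=\hat\lambda_g$, and $\ell=\lambda_g$ by Lemma \ref{runge}.

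This proves \eqref{kernel} at Lebesgue points of $\D$, and it holds with $E=0$ off $\D$. By \eqref{triang}, $c(g^i_z)$ is a fixed linear function of finitely many values $Pf(z)$. It therefore extends continuously to all points, and Lemma \ref{multi} extends \eqref{kernel}.
\end{proof}

\begin{Lemma}\label{ward}
For fixed $y$ we have $L\,E(\cdot,y)=Jh\nabla G_y$ in $\C\setminus\{y\}$. Moreover
\begin{equation}\label{sym}
\Re E(x,y)+\Re E(y,x)=\dot G(x,y),\qquad x\ne y .
\end{equation}
\end{Lemma}
\begin{proof}
On a disc $D$ not containing $y$, approximate $G_y$ by real parts of entire solutions $f_j$. By \eqref{kernel}, $Pf_j(x)\to[E(x,\cdot),G_y]$ locally uniformly in $D$. Green's identity turns this bracket around $x$ into $E(x,y)$. There is no contribution from infinity, since $E(x,w)=O(1/|w|)$. The equation in Lemma \ref{P} passes to the limit by (Q3).

For fixed $x$, the difference of the two sides of \eqref{sym} is thus $\gamma$-harmonic in $y\ne x$. If $y\notin\overline\D$, then $E(y,\cdot)=0$, and $\dot u=\Re E(\cdot,y)$ is a compactly supported $W^{1,p}$ solution of $\div(\gamma\nabla\dot u+h\nabla G_y)=0$ in $\C$. Testing with $G_x$ gives $\dot u(x)=\dot G(x,y)$. So \eqref{sym} holds for these $y$, and for all $y\neq x$ by unique continuation.
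\end{proof}

\subsection{Order one}

\begin{Prop}\label{one}
All the multipoles $g_x^i$ have order at most one.
\end{Prop}
\begin{proof}
Let $m$ be the largest order that occurs, and suppose $m\ge2$. By the compactness in Lemma \ref{multi}, the set of $x$ where it occurs is open. So this set contains a Lebesgue point $z\in\D$. Put
\[
N(r)=\sup\{|g_x^i(y)|:\ i=1,2,\ |x-z|\le r,\ |y-z|\ge2r\}.
\]
This is locally bounded for $r>0$, and $N(r)\ge r^{-m+o(1)}$ by Lemma \ref{blow}(a). Choosing points where $r^{3/2}N(r)$ nearly attains its supremum on $[1/j,1]$, we obtain $r_j\to0$ with
\begin{equation}\label{doubling}
N(\lambda r_j)\le2\lambda^{-3/2}N(r_j),\qquad1\le\lambda\le1/r_j .
\end{equation}

Consider $E_j(\zeta,\eta)=\tilde E(z+r_j\zeta,z+r_j\eta)/N(r_j)$. By (Q2), every $g\in\M_n(x)$ satisfies
\[\sup_{|y-x|\ge\rho}|g|\le C\sup_{|y-x|\ge2\rho}|g|.\]
Together with \eqref{doubling}, this bounds the rescaled multipoles and the $E_j$ locally off the diagonal. They are equicontinuous in both variables, by (Q3) and Lemma \ref{ward}. So a subsequence converges to a kernel $E_\infty$. It is holomorphic in $\zeta\neq\eta$, since the source in Lemma \ref{ward} is divided by $N(r_j)\to\infty$.

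Every limit of the rescaled functions $\tilde g^i_x$ is holomorphic off its pole, tends to zero at infinity by \eqref{doubling}, and is zero or at most $m$-to-one. Hence
\[
E_\infty(\zeta,\eta)=\sum_{l=1}^m\frac{a_l(\zeta)}{(\eta-\zeta)^l}+\sum_{l=1}^m\frac{b_l(\zeta)}{(\bar\eta-\bar\zeta)^l}.
\]
The supremum defining $N(r)$ is attained with $|y-z|=2r$. So one of these holomorphic limits is nonzero, and then so is its real part. Thus $E_\infty\not\equiv0$.

The coefficients are smooth, being locally determined by finitely many values of $\eta$. Applying $\overline\partial_\zeta$ gives successively $b_m=\dots=b_1=0$, and shows that the $a_l$ are entire. By \eqref{doubling}, $|a_l(\zeta)|\le C\lambda^{l-3/2}$ for $|\zeta|\le\lambda$ and $\lambda\ge1$. So $a_1=0$ and $a_2$ is constant.

Suppose $m=2$. Then $E_\infty=a_2(\eta-\zeta)^{-2}$ is symmetric. But $\Re E_\infty$ is antisymmetric, by \eqref{sym} and \eqref{Gdot}, since $\log(1/r_j)=o(N(r_j))$. So $a_2=0$, a contradiction.

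Suppose $m\ge3$. Given $\theta\in\C$, Lemma \ref{blow}(b) provides $k_j$ with $\theta_{r_j}(k_j)=\theta$. Let $x_j=z+r_j\zeta$. By \eqref{kernel}, Lemma \ref{blow}(c) and \eqref{flat},
\[
\frac{\widetilde{PF_\xi}(x_j,k_j)}{N(r_j)\,\tilde F_\xi(x_j,k_j)}\longrightarrow\beta=2\pi\gamma_0\sum_{l=1}^m\frac{a_l(\zeta)\theta^l}{(l-1)!},
\]
uniformly in $\xi\neq0$. So $B(x_j,k_j)/N(r_j)$, conjugated by $w\mapsto\tilde w$, tends to multiplication by $\beta$, whose trace is $2\Re\beta$. On the other hand,
\[
|\tr B(x_j,k_j)|\le C\langle k_j\rangle^2\le r_j^{-2-o(1)}=o(N(r_j)).
\]
Hence $\Re\beta=0$ for all $\theta$ and $\zeta$. All the $a_l$ vanish, which is again a contradiction.
\end{proof}

\section{Proof of the theorems}\label{end}

\subsection{Construction of the flow}\label{flow}
By Proposition \ref{one}, $g^1_x=g_{x,c(x)}\in\M_1(x)$, where $c:\C\to\C$ is continuous and vanishes off $\D$.

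\paragraph{Coordinates.}
Put $U(x)=\phi_x(x)/2\pi$, so that
\[G(x,y)=-\frac1{2\pi}\log|y|+\Re\frac{U(x)}y+O(|y|^{-2}).\]
Comparing the two expressions in \eqref{rep} gives $2\pi(U(x)-U(x'))=\phi(x)-\phi(x')$ with $\phi=\phi_{x,x'}$. By (Q2), $U$ is continuous, injective and proper, so it is a homeomorphism of $\C$.

As $x,x'\to x_0$, the second solution in \eqref{rep} equals
\[
\frac{U(x)-U(x')}{\phi-\phi(x')}\,(1+o(1)),
\]
locally uniformly off $x_0$. After division by $|U(x)-U(x')|$, every limit of these solutions lies in $\M_1(x_0)$. By the uniqueness in Lemma \ref{multi},
\[
G(x,y)-G(x',y)=\Re g_{x_0,\,U(x)-U(x')}(y)+o(|U(x)-U(x')|).
\]
Thus, in the coordinates $U$, Green's function is $C^1$ off the diagonal, and its derivative in $x$ in the direction $c(x)$ is $\Re E(x,y)$.

\paragraph{Trajectories.}
By Peano's theorem, $\frac d{dt}U(x_t)=c(x_t)$ has a global solution through each point. For two trajectories, \eqref{sym} gives
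\begin{equation}\label{ode}
\frac d{dt}G(x_t,y_t)=\dot G(x_t,y_t)
\end{equation}
as long as they are distinct. On bounded sets, $|\dot G|\le C(1+|G|)$ and $G\to\infty$ at the diagonal, by \eqref{rep}, \eqref{Gdot} and (Q2). By Gronwall's inequality, distinct trajectories never meet. So trajectories are unique, and they define a continuous group of homeomorphisms $\Phi_t$, equal to the identity off $\D$.

For three trajectories let $q=G(x_t,y_t)-G(x'_t,y_t)$. By \eqref{rep} and (Q2), $1+|q|$ is comparable to $1+\big|\log(|x_t-y_t|/|x'_t-y_t|)\big|$. So \eqref{Gdot} and \eqref{ode} give
\begin{equation}\label{qprime}
|q'|\le C(1+|q|).
\end{equation}
If $|x_0-y_0|=|x_0'-y_0|$, the ratio $|x_t-y_t|/|x'_t-y_t|$ is therefore uniformly bounded for bounded $t$. By the metric definition of quasiconformality, $\Phi_t$ is a quasiconformal flow.

\paragraph{Identification of $h$.}
For a constant positive definite matrix $A$, let
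\[
\Gamma_A(\zeta)=-\frac{\log(A^{-1}\zeta\cdot\zeta)}{4\pi\sqrt{\det A}},\qquad
\Theta(A)=\big(\Gamma_A(\zeta)-\Gamma_A(1)\big)_{\zeta=2,\,i,\,1+i}.
\]
The first component of $\Theta$ determines $\det A$, and the other two then determine $A^{-1}$ up to a factor. So $\Theta$ is a diffeomorphism onto an open subset of $\R^3$.

Call $(s,z)$ \emph{regular} if $\Phi_s$ has an invertible differential $M$ at $z$, and $y=\Phi_s(z)$ is a Lebesgue point of $\gamma$ and $h$. For each $s$, almost every $z$ is regular. Write $\sigma_s=\Phi_s^*(\gamma I)(z)$ and $h_s=\Phi_s^*h(z)$, and put
\[
q_r(s)=\Big(G(\Phi_s(z+r\zeta),\Phi_s(z))-G(\Phi_s(z+r),\Phi_s(z))\Big)_{\zeta=2,\,i,\,1+i}.
\]

At a regular pair, rescale the Green functions about $y$ by the factor $r$. Modulo constants they converge to translates of $\Gamma=\Gamma_{\gamma(y)I}$, since any limit is harmonic off its pole, grows at most logarithmically and has unit flux. Their gradients converge in $L^2_{loc}$ off the poles. By \eqref{dyadic}, small neighbourhoods of the poles and of infinity contribute uniformly little to the integral for $q_r'$ given by \eqref{ode}. So, as $r\to0$, the components of $q_r(s)$ and $q'_r(s)$ tend to
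\[
\Gamma(M\zeta)-\Gamma(M1)\qquad\text{and}\qquad-\int_\C h(y)\nabla\big(\Gamma(\cdot-M\zeta)-\Gamma(\cdot-M1)\big)\cdot\nabla\Gamma .
\]
By Green's identity, the second expression is the derivative of $\Gamma_A(M\zeta)-\Gamma_A(M1)$ at $A=\gamma(y)I$ in the direction $h(y)$. After the linear change of variables $M$, this says that
\[q_r(s)\to\Theta(\sigma_s),\qquad q_r'(s)\to D\Theta(\sigma_s)h_s .\]

By Fubini's theorem, almost every $z$ is regular for $s=0$ and for almost every $s$. For such $z$, \eqref{qprime} and dominated convergence give
\[
\Theta(\sigma_t)=\Theta(\sigma_0)+\int_0^tD\Theta(\sigma_s)h_s\,ds
\]
at every regular time $t$. For bounded $s$, the matrices $\sigma_s$ stay in a compact set of positive definite matrices. Applying $\Theta^{-1}$, we see that at regular times $\sigma_t$ agrees with a locally Lipschitz function whose derivative is $h_t$ almost everywhere. This is \eqref{lie}.

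\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{aniso}]
Necessity has just been shown. Conversely, assume \eqref{lie}, so that $\sigma_t=\Phi_t^*\sigma=\sigma+O(t)$ in $L^\infty$. Let $u,v\in H^1(\D)$ be $\sigma$-harmonic. Then $u_t=u\circ\Phi_t$ is $\sigma_t$-harmonic with the same trace as $u$. Hence $\nabla u_t=\nabla u+O(t)$ in $L^2$, and likewise for $v$. Since $\Lambda_{\sigma_t}=\Lambda_\sigma$,
\begin{align*}
0=\int_\D(\sigma_t-\sigma)\nabla u_t\cdot\nabla v&=\int_0^t\!\!\int_\D(\Phi_s^*h)\nabla u_s\cdot\nabla v_s\,ds+O(t^2)\\
&=t\int_\D h\nabla u\cdot\nabla v+O(t^2).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $h$ is real and $\overline\Omega\subset\D$. Extend $\gamma$ by $1$ and $h$ by $0$. Functions that are $\gamma$-harmonic in $\D$ are so in $\Omega$, hence $\Lambda'_\gamma[h]=0$ in $\D$. Apply Theorem \ref{aniso} to $\gamma I$ and $hI$. Since
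\[\Phi_s^*(hI)=\big((h/\gamma)\circ\Phi_s\big)\,\Phi_s^*(\gamma I),\]
for almost every $z$ the right side $A(t)$ of \eqref{lie} solves $A'=a(t)A$ with $a$ scalar. So $\Phi_t^*(\gamma I)$ is scalar, which means that $\Phi_t$ is conformal. Being the identity off $\D$, it is the identity. Now \eqref{lie} reads $th=0$.
\end{proof}

The last step is a compactness argument of the kind used in \cite{Bo,AAS}.

\begin{proof}[Proof of Theorem \ref{stab}]
If the estimate fails for some $\varepsilon$, there are $\gamma_1^N,\gamma_2^N\in\mathcal F$ whose difference $d_N$ satisfies
\[t_N:=\|d_N\|_{L^2}>N\rho_N+\varepsilon\|d_N\|_X .\]
Then $h_N=d_N/t_N$ is bounded in $X$. Along a subsequence, $t_N\to t$, and $h_N\to h$, $\gamma^N_l\to\gamma_l$ boundedly and almost everywhere. Here $\|h\|_{L^2}=1$ and $\gamma_1-\gamma_2=th$.

Let $u^{l,N}_\varphi$ and $u^l_\varphi$ solve the Dirichlet problems for $\gamma_l^N$ and $\gamma_l$. Then
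\[\|\nabla(u^{l,N}_\varphi-u^l_\varphi)\|_2\le K\|(\gamma_l^N-\gamma_l)\nabla u^l_\varphi\|_2\to0.\]
For $i,j\le N$, Alessandrini's identity gives
\[
\Big|\int_\Omega h_N\nabla u^{1,N}_{\varphi_i}\cdot\nabla u^{2,N}_{\varphi_j}\Big|\le\frac{\rho_N}{t_N}<\frac1N .
\]
So $\int_\Omega h\nabla u^1_\varphi\cdot\nabla u^2_\psi=0$ for all $\varphi,\psi$. If $t=0$, this contradicts Theorem \ref{main}. If $t>0$, then $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$ although $\gamma_1\ne\gamma_2$. By the Dirichlet principle, the extensions by $1$ to a larger disc also have equal boundary maps, which contradicts \cite{AP}.

Finally, $C\rho_N\le C_\varepsilon\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|$, so \eqref{relative} holds with $\eta(s)=\inf_\varepsilon(C_\varepsilon s+\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lip}]
Consider the quotients $d/\|d\|_\infty$, where $d$ is a nonzero difference of elements of $\mathcal F$. They form a relatively compact set in $L^\infty$, because short secants approach unit tangent vectors. In particular $\|d\|_\infty\le C_0\|d\|_2$. Let $X$ be their span, normed by the Minkowski functional of their absolutely convex hull. Then $X$ satisfies the hypotheses of Theorem \ref{stab}, and $\|d\|_X\le\|d\|_\infty$. Take $\varepsilon=1/(2C_0)$ and absorb the last term.
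\end{proof}

\end{document}
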